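\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Laminations with interior points]{Compact laminations with interior points in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact subset of $\CP^2$ which is laminated by holomorphic curves, with no singular points and no compact leaves, can have non-empty interior. It can even contain any given compact subset of $\mathbb{C}^2$. It follows that every smooth projective surface contains such a lamination with interior points. The examples are deformations of a pencil of conics in which the base points are replaced by infinite trees of conics.
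\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

Any two compact curves in $\CP^2$ meet, and every holomorphic foliation of $\CP^2$ has singular points. Both facts limit the ways in which part of the plane can be filled by disjoint holomorphic curves without boundary. The natural setting in which to study this limitation is the following.

\begin{definition}\label{def:lam}
A compact lamination in a complex surface is a non-empty compact subset $X$ together with a partition into connected, injectively immersed holomorphic curves, called leaves, with the following property. In suitable holomorphic coordinates, every point has a neighborhood in $X$ which is the image of a topological embedding
\[\mathbb{D}\times T\rightarrow \mathbb{C}^2,\qquad (z,\tau)\mapsto (z,f_\tau(z)),\]
where each $f_\tau$ is holomorphic and its graph is an open subset of a leaf.
\end{definition}

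No singular points are allowed in definition \ref{def:lam}. Smooth algebraic curves are the trivial examples. Ghys asked whether $\CP^2$ contains any other (\cite{Gh99}; see also \cite{Za98,FS05}). The question extends the problem of Camacho, Lins Neto and Sad on exceptional minimal sets of holomorphic foliations \cite{CLS88}; for recent work on the latter see \cite{CR26}. As explained in \cite{Du21}, a negative answer has generally been expected. Forn{\ae}ss and Sibony proved that a compact lamination of class $C^1$ in $\CP^2$ carries a unique directed harmonic current of mass one \cite{FS05}.

There are examples as soon as one of the requirements is relaxed. Laminations in projective spaces of higher dimension are constructed in \cite{De08,FSW11}, and laminated sets with singularities in $\CP^2$ are studied in \cite{AR23}. Approximately holomorphic methods are applied to the question in \cite{DK18}. The work closest to ours is due to Deroin \cite{De06}. Using branched surfaces, he constructed compact laminations in $\CP^2$ whose leaves are holomorphic for a Lipschitz almost complex structure close to the standard one. Their transversals are totally disconnected, of Hausdorff dimension less than $1.631$.

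In this paper we keep the standard complex structure and ask how large a compact lamination can be. Can it have positive volume? Can it contain an open set?

Let us describe why a pencil is a good place to start. Its smooth members are disjoint except at the base points, where they look like the lines $y=cx$. For fixed $t\neq 0$ the hyperbolas
\[x(y-cx)=t,\qquad c\in\mathbb{C},\]
are smooth and pairwise disjoint, so locally the base point can be removed. In exchange every curve acquires a new end, which follows the line $x=0$. In a pencil of conics we let this end follow a fixed member until it reaches the other three base points. There we repeat the operation, and so on indefinitely. Many sheets are thus merged into a thin bundle, as in the branched manifolds of Williams \cite{Wi74} and in \cite{De06}.

The difficulty is to keep the sheets of a bundle disjoint. The difference of two of them is approximately a section of the normal bundle of the conic, which has degree four. This section has a pole of order three where the sheets enter, so it must have seven zeros. We shall place all of them at the three exits, and do the same on each subsequent conic. Because there are three exits and only one entrance, the orders involved remain bounded.

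\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $E\subset\CP^2$ be a compact set disjoint from some line. Then there exists a compact lamination $X\subset \CP^2$ without compact leaves which is the closure of a connected open set containing $E$.
\end{theorem}

\begin{remark}
In particular the volume of $X$ can be arbitrarily close to that of $\CP^2$. It cannot be equal to it. Otherwise $X=\CP^2$ and $T\CP^2$ would split topologically into complex line bundles, whereas the polynomial $1+3h+3h^2$ giving its Chern classes has no linear factor over $\mathbb{Z}$.
\end{remark}

Theorem \ref{thm:main} is a consequence of the following result on the removal of base points.

\begin{theorem}\label{thm:pencil}
Let $\{Q_\lambda\}$ be a pencil of conics with exactly four base points. There is a finite set $\Sigma$ of parameters with the following property. Let $A$ be a non-empty compact set of parameters disjoint from $\Sigma$, and let $\lambda_1,\dots,\lambda_4$ be distinct parameters not in $A\cup\Sigma$. Then for all small $t>0$ there is a compact lamination without compact leaves
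\[X_t=K\sqcup\bigsqcup_{\lambda\in A}L_\lambda\subset \CP^2\]
such that:
\begin{enumerate}
\item Each $L_\lambda$ is a leaf, homeomorphic to the complement of a Cantor set in the sphere. Its closure is $L_\lambda\cup K$, and $K$ is the only minimal set.
\item The union $U$ of the leaves $L_\lambda$, $\lambda\in\mathrm{int}A$, is open in $\CP^2$, and $\lambda\colon U\rightarrow \mathrm{int}A$ is a holomorphic submersion.
\item There is no non-zero transverse invariant measure.
\item As $t\rightarrow 0$, $X_t$ converges to the union of the conics $Q_\lambda$, $\lambda\in A\cup\{\lambda_1,\dots,\lambda_4\}$. Away from the base points its tangent lines converge to those of the pencil.
\end{enumerate}
\end{theorem}

We record two further consequences.

\begin{corollary}\label{cor:surf}
Every smooth complex projective surface contains a compact lamination with non-empty interior and without compact leaves.
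\end{corollary}

\begin{corollary}\label{cor:levi}
There is an embedded, non-compact, real analytic Levi-flat hypersurface in $\CP^2$ on which the Fubini-Study metric induces a complete metric.
\end{corollary}

The leaves are assembled from two kinds of pieces. Section \ref{sec:def} introduces the first kind, deformations of a conic with four holes. Section \ref{sec:necks} deals with the second, the annuli which join them. In section \ref{sec:glue} we solve all the gluing equations at once by the implicit function theorem. In section \ref{sec:lam} we show that the pieces are disjoint and prove the results above.

\section{Definitions and basic results}\label{sec:def}

\subsection{The pencil}
Let $p_1,\dots,p_4$ be the base points. Two distinct members of the pencil meet exactly at these points, and they do so transversely. Let $\pi\colon\CP^2\backslash\{o\}\rightarrow\CP^1$ be the projection from a point $o$ which is on none of the lines $p_ip_j$. We choose affine coordinates $(z,w)$, on a chart containing the base points, in which $\pi=z$.

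Let $R$ be an equation of the member through $o$; it has degree one in $w$. The other members have equations
\[Q_\lambda=Q_0+\lambda R,\qquad \lambda\in\mathbb{C},\]
which are monic of degree two in $w$. We use the same symbol for a conic and for its equation. The finite set $\Sigma$ consists of $\infty$ and of those $\lambda$ for which $Q_\lambda$ is singular, or is tangent to a fiber of $\pi$ at a base point.

Let $A,\lambda_1,\dots,\lambda_4$ be as in theorem \ref{thm:pencil}. Choose an open neighborhood $A'$ of $A$ whose closure misses $\Sigma$ and the $\lambda_i$. Choose one more parameter $\lambda_*$ outside all these sets, and put
\[\Gamma=\overline{A'}\cup\{\lambda_*,\lambda_1,\dots,\lambda_4\}.\]
Fix disjoint closed disks $D_i$ centered at $\pi(p_i)$, over which every $Q_\lambda$, $\lambda\in\Gamma$, is unramified. Let $\Omega\subset\CP^1$ be the complement of their interiors.

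When working over $D_i$ we translate and rescale $z$ so that $D_i$ is the unit disk, and we often omit the index $i$. There
\[Q_\lambda=(w-\ell_\lambda(z))(w-\ell'_\lambda(z)),\]
where the graph of $\ell_\lambda$ is the one through $p_i$. For all $\lambda,\mu\in\Gamma$ the function $\ell_\lambda-\ell'_\mu$ has no zeros in $D_i$. Evaluating $Q_\mu$ on the graph of $\ell_\lambda$ gives
\begin{equation}\label{eq:diff}
\ell_\mu-\ell_\lambda=(\lambda-\mu)\frac{R(z,\ell_\lambda)}{\ell_\lambda-\ell'_\mu}.
\end{equation}
The fraction is $z$ times a function without zeros, and it is continuous in $(\lambda,\mu)\in\Gamma^2$. In particular, for $\lambda\neq\lambda_i$ we have over $D_i$
\[e_\lambda:=\ell_\lambda-\ell_{\lambda_i}=z\,m_\lambda(z),\]
where $m_\lambda$ has no zeros.

\subsection{Bodies}
Let $\W$ be the Banach algebra of absolutely convergent series $f=\sum_{n\in\mathbb{Z}}[f]_nz^n$ on the unit circle. We write $P_{<k}$ for the projection onto the terms of index less than $k$, and we put $P_-=P_{<0}$ and $P_+=1-P_-$. The elements of the subalgebra $\W_+=P_+\W$ extend holomorphically to the disk.

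Multiplication by a unit $m$ of $\W_+$ preserves $z^k\W_+$. Hence $P_{<k}f$ and $P_{<k}(mf)$ determine each other and have comparable norms. We shall use this without further mention.

Let $\B$ be the Banach space of expressions $\sigma=b(z)w+c(z)$, where $b$ and $c$ are sections of $\mathcal{O}(1)$ and $\mathcal{O}(2)$ which are continuous on $\Omega$, holomorphic in its interior, and have boundary values in $\W$. For instance $R\in\B$. We regard $\sigma$ as a section of $\mathcal{O}_{\CP^2}(2)$ over $\pi^{-1}(\Omega)$.

For $\lambda\in\Gamma$ and $\sigma$ small, the roots of $Q_\lambda+\sigma$ over $\partial D_i$ are
\[\ell_\lambda+\varphi_i(\sigma),\qquad \ell'_\lambda+\psi_i(\sigma).\]
The maps $\varphi_i,\psi_i$ take values in $\W$, vanish at $\sigma=0$, and are holomorphic in $\sigma$ and $\lambda$. Their derivatives at $\sigma=0$ are
\[\dot\varphi_i(\sigma)=\frac{\sigma(z,\ell_\lambda)}{\ell'_\lambda-\ell_\lambda},\qquad
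\dot\psi_i(\sigma)=\frac{\sigma(z,\ell'_\lambda)}{\ell_\lambda-\ell'_\lambda}.\]

\begin{definition}
A small $\sigma\in\B$ is admissible for $Q_\lambda$ if $\psi_i(\sigma)\in\W_+$ for all $i$. Its body is the union of the curve $\{Q_\lambda+\sigma=0\}$ over $\Omega$ and of the four graphs of $\ell'_\lambda+\psi_i(\sigma)$ over the disks $D_i$. We call these graphs caps.
\end{definition}

The discriminant of $Q_\lambda+\sigma$ has two simple zeros in $\Omega$, by Rouch\'e's theorem. Together with Morera's theorem along the circles, this shows that a body is a smooth holomorphic sphere with four holes. Its boundary consists of the graphs of $\ell_\lambda+\varphi_i(\sigma)$.

\begin{lemma}\label{lem:cousin}
Let $\lambda\in\Gamma$ and let $k_1,\dots,k_4$ be integers with sum $5$. Then
\[\B\longrightarrow\prod_{i=1}^4\left(P_{<k_i}\W\times P_-\W\right),\qquad
\sigma\longmapsto\left(P_{<k_i}\dot\varphi_i(\sigma),\,P_-\dot\psi_i(\sigma)\right)_i\]
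is an isomorphism. Its inverse is bounded uniformly on $\Gamma$ and is holomorphic in $\lambda\in A'$.
\end{lemma}
\begin{proof}
Since $Q_\lambda$ is monic of degree two in $w$, restriction identifies $\B$ with the space of holomorphic sections of $\mathcal{O}(2)$ on $Q_\lambda\cap\pi^{-1}(\Omega)$ with boundary values in $\W$. The line bundle $\mathcal{O}(2)|_{Q_\lambda}(-\sum k_ip_i)$ has degree $-1$ on a rational curve, so its $H^0$ and $H^1$ vanish.

An element of the kernel extends across the eight circles to a global section of this bundle, and hence it is zero. An element of $P_{<k}\W$ extends holomorphically to $|z|>1$. Thus an element of the target defines, after multiplication by $\pm(\ell'_\lambda-\ell_\lambda)$, a Cousin problem on outer collars of the eight circles. A solution of this problem is a preimage. The last assertion follows from the holomorphic dependence of the map on $\lambda$ and the compactness of $\Gamma$.
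\end{proof}

We say that $s\in\B$ is zero-free for $Q_\lambda$ if it has no zeros on $Q_\lambda\cap\pi^{-1}(\Omega)$ and every $\dot\psi_i(s)$ is a unit of $\W_+$. Any meromorphic section of $\mathcal{O}(2)|_{Q_\lambda}$ with divisor $\sum n_ip_i$ gives such an $s$, and then $\dot\varphi_i(s)$ has winding number $n_i$. An example is $R$.

\begin{lemma}\label{lem:bodies}
Given a compact family of pairs $(\lambda,s)$ with $s$ zero-free for $Q_\lambda$, there is $\delta>0$ with the following property. Let $\sigma,\sigma'$ be admissible for $Q_\lambda$, of norm at most $\delta$, and suppose that
\[\|\sigma'-\sigma-\gamma s\|\leq\delta|\gamma|\]
for some $\gamma\in\mathbb{C}^*$. Then their bodies are disjoint. Moreover $\varphi_i(\sigma')-\varphi_i(\sigma)$ has no zeros on the circle, and it has the same winding number as $\dot\varphi_i(s)$.
\end{lemma}
\begin{proof}
The section $s$ is bounded away from zero near $Q_\lambda\cap\pi^{-1}(\Omega)$. On the part of the first body which lies over $\Omega$ we therefore have $Q_\lambda+\sigma'=\sigma'-\sigma=\gamma(s+O(\delta))\neq 0$. By the mean value theorem
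\[\psi_i(\sigma')-\psi_i(\sigma)=\gamma(\dot\psi_i(s)+O(\delta)).\]
This is a unit of $\W_+$, so the caps are disjoint. The same formula for $\varphi_i$ gives the last assertion.
\end{proof}

\section{Necks}\label{sec:necks}

In this section we work over one disk $D_i$, with the fiber coordinate $W=w-\ell_{\lambda_i}(z)$. From now on we write $t=\ep^2$. The symbols $O(\cdot)$ and $C$ refer to constants which depend only on the data fixed in section \ref{sec:def}.

\begin{definition}
A pair $(u,v)\in\W^2$ is glued if $u+v$ and $uv$ belong to $\W_+$. Its neck is the curve
\[\{W^2-(u+v)W+uv=0\}\]
over $D_i$, whose boundary consists of the graphs of $u$ and $v$.
\end{definition}

The pairs that we shall meet satisfy
\begin{equation}\label{eq:shape}
u=e+O(t),\qquad v=O(t),\qquad P_-v=tz^{-1}+O(t^2),
\end{equation}
where $e=zm$ is one of the functions $e_\lambda$. For such a pair we put
\[\omega=(\omega_u,\omega_v):=(u-P_+v,\;v-P_+v).\]
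If the pair is glued, then the functions
\begin{equation}\label{eq:norm}
\omega_u+\omega_v=e+O(t),\qquad \omega_u\omega_v=t(m+O(t))
\end{equation}
belong to $\W_+$, and the second one is a unit of $\W_+$.

\begin{lemma}\label{lem:neck}
For small $t>0$ the following holds.
\begin{enumerate}
\item The neck of a glued pair satisfying (\ref{eq:shape}) is a smooth annulus, at Hausdorff distance $O(\ep)$ from $\{W(W-e)=0\}$.
\item Let $(u,v)$ and $(u',v')$ be two such pairs, possibly with different functions $e$. Suppose that $u'-u$ and $v'-v$ have no zeros on the circle, and that their winding numbers add up to $-2$. Then the two necks are disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
The discriminant is $(u-v)^2=(\omega_u+\omega_v)^2-4\omega_u\omega_v$. It has winding number two, and hence two zeros in the disk. At $z=\ep\zeta$, with $\zeta$ bounded, it equals $t(m(0)^2\zeta^2-4m(0)+O(\ep))$ by (\ref{eq:norm}). So the zeros are simple and the neck is a smooth annulus. Its equation differs from $W(W-e)$ by $O(t)$, which gives the bound on the distance.

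The resultant of the two quadratic equations in point 2 lies in $\W_+$. On the circle it equals $(u'-u)(v'-v)(u-v')(v-u')$. Each of the last two factors has winding number one. Therefore the resultant has winding number zero and has no zeros in the disk.
\end{proof}

The next lemma compares the gluing conditions for two pairs. The freedom in the choice of the integer $a$ is what will allow us to prescribe orders of vanishing. For $g=(g_u,g_v)\in\W^2$ let
\[\Lambda_0(g)=\left(P_-g_u,\;P_-g_v,\;[g_u]_0-[g_v]_0\right)\in P_-\W\times P_-\W\times\mathbb{C}.\]

\begin{lemma}\label{lem:transfer}
There are bounded linear operators $\Lambda_{u,v}$, depending holomorphically on $(u,v)$ near $(e,0)$, with $\Lambda_{e,0}=\Lambda_0$ and with the following property. Let $(u,v)$ be a glued pair satisfying (\ref{eq:shape}), let $(u',v')\in\W^2$ be arbitrary, and let $a\in\mathbb{Z}$. Then $(u',v')$ is glued if and only if $\Lambda_{u,v}(g)=0$, where
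\begin{equation}\label{eq:g}
g=\left((u'-u)(u-v')\,\omega_u^{-a},\;\;(v'-v)(v-u')\,\omega_v^{-a}\right).
\end{equation}
\end{lemma}
\begin{proof}
Since $u-v$ is invertible in $\W$, every $g\in\W^2$ can be written uniquely as $(\alpha u+\beta,\alpha v+\beta)$ with $\alpha,\beta\in\W$. Put $F_{u,v}(g)=(P_-\alpha,P_-\beta)$. The operators $F_{e,0}$ and $\Lambda_0$ are surjective. They have the same kernel, which is given by $g_v\in\W_+$ and $g_u-g_v\in z\W_+$. Hence $\Lambda_0=JF_{e,0}$ for an isomorphism $J$, depending continuously on $e$. We define $\Lambda_{u,v}=JF_{u,v}$.

Let $\mathcal{R}$ be the kernel of $\Lambda_{u,v}$. The difference
\[(W-u)(W-v)-(W-u')(W-v')\]
has the form $\alpha W+\beta$, and $(u',v')$ is glued exactly when $\alpha,\beta\in\W_+$. Evaluating the difference at $W=u$ and $W=v$ proves the lemma for $a=0$.

Because $(u,v)$ is glued, $\mathcal{R}$ is a subring of $\W^2$ containing the diagonal copy of $\W_+$. It contains $\omega$, and also $(\omega_v,\omega_u)=(\omega_u+\omega_v)-\omega$. The product of these two elements is a unit of $\W_+$ by (\ref{eq:norm}). So $\omega$ is a unit of $\mathcal{R}$, and the general case follows.
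\end{proof}

\section{Gluing along trees}\label{sec:glue}

\subsection{Vertices and weights}
A word is a non-empty sequence $I=i_1\dots i_n$ of elements of $\{1,2,3,4\}$ in which consecutive letters are different. We write $|I|=n$. A root is an element of $A'\cup\{*\}$, where $*$ stands for $\lambda_*$. A vertex is a root, possibly followed by a word. Concatenations are always understood to have different consecutive letters.

The type $c(x)$ of a vertex $x$ is $\lambda$ if $x$ is the root $\lambda$, and it is $\lambda_i$ if $x$ ends in $i$. We are going to attach to $x$ an element $\sigma_x\in\B$ which is admissible for $Q_{c(x)}$. The maps $\varphi_j,\psi_j$, when applied to $\sigma_x$, are those of this conic. The vertices $x$ and $xj$ are to be joined over $D_j$ by the neck of the pair
\begin{equation}\label{eq:pair}
(u_{xj},v_{xj}):=\left(e_{c(x)}+\varphi_j(\sigma_x),\;\varphi_j(\sigma_{xj})\right).
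\end{equation}

For a word $I=i_1\dots i_n$ we put $a(I)=2$ if $i_{k+1}\equiv i_k+1 \pmod 4$ for all $k<n$, and $a(I)=4$ otherwise. Then $a(i)=2$ for a single letter, and
\begin{equation}\label{eq:balance}
\sum_{j\neq i_n}a(Ij)=a(I)+8,\qquad a(jI)\geq a(I).
\end{equation}
By the first relation, lemma \ref{lem:cousin} applies to the integers
\begin{equation}\label{eq:k}
k_{i_n}=-a(I),\qquad k_j=a(Ij)-1\quad(j\neq i_n).
\end{equation}
Let
\[h(I)=\sum_{k=1}^na(i_1\dots i_k),\qquad \vartheta(I)=\ep^{2h(I)-n+1}.\]
For $|\ep|<1$ we have
\begin{equation}\label{eq:weights}
\vartheta(i)=t^2,\qquad \vartheta(Ij)=\ep^{-1}t^{a(Ij)}\vartheta(I),\qquad |\vartheta(jI)|\leq|\ep|^3|\vartheta(I)|.
\end{equation}
The inequality comes from the second relation in (\ref{eq:balance}).

\begin{proposition}\label{pro:exist}
For all small $t>0$ there are admissible elements $\sigma_x=O(t)$, depending holomorphically on the root when it lies in $A'$, such that:
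\begin{enumerate}
\item All the pairs (\ref{eq:pair}) are glued and satisfy (\ref{eq:shape}).
\item $\|\sigma_{xI}-\sigma_{*I}\|\leq C\vartheta(I)$ for every vertex $x$ and every word $I$.
\end{enumerate}
\end{proposition}

\subsection{Proof of proposition \ref{pro:exist}}
We rescale the unknowns and the equations so that they make sense at $\ep=0$. Until stage 4 we allow $\ep$ to be complex.

\medskip
\emph{Stage 1. The unknowns.}
Let $\mathcal{T}=A'\cup\{*1,*2,*3,*4\}$. We call $*$ and the elements of $\mathcal{T}$ basic vertices. Every other vertex can be written uniquely as $rI$, with $r\in\mathcal{T}$ and $I$ a word. We set
\begin{equation}\label{eq:ansatz}
\sigma_x=tS_x\quad(x\text{ basic}),\qquad \sigma_{rI}=\sigma_{*I}+\vartheta(I)S_{rI}.
\end{equation}
The unknown $S=(S_x)$ belongs to the Banach space of bounded families in $\B$ which are holomorphic in the root $\lambda\in A'$.

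Formula (\ref{eq:ansatz}) defines every $\sigma_x$ by induction on the length of the word. For bounded $S$, summing a geometric series with the help of (\ref{eq:weights}) gives point 2 of the proposition. It also gives
\[\sigma_x=tS_{*i}+O(t^2)\quad\text{if $x$ ends in $i$.}\]
We introduce the rescaled boundary values
\[Y_{x,j}=\frac{\varphi_j(\sigma_x)}{t},\qquad
Z_{rI,j}=\frac{\varphi_j(\sigma_{rI})-\varphi_j(\sigma_{*I})}{\vartheta(I)}
=\int_0^1d\varphi_j\left(\sigma_{*I}+\tau\vartheta(I)S_{rI}\right)S_{rI}\,d\tau.\]
We define $Y'_{x,j}$ and $Z'_{rI,j}$ in the same way, using $\psi_j$. These functions are holomorphic in $(\ep,S)$, and they are uniformly bounded for $S$ bounded and $\ep$ small. At $\ep=0$ we have $Y_{x,j}=\dot\varphi_j(S_x)$ for basic $x$, and $Z_{rI,j}=\dot\varphi_j(S_{rI})$, and similarly for $Y'$ and $Z'$.

\medskip
\emph{Stage 2. The equations.}
There are five groups of equations.

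(a) For all $j$ we require $P_-Y'_{x,j}=0$ if $x$ is basic, and $P_-Z'_{x,j}=0$ otherwise.

(b) For each $i$ write $\eta=Y_{*,i}$ and $V=Y_{*i,i}$, so that $(u_{*i},v_{*i})=(e_*+t\eta,\,tV)$. We require
\begin{gather*}
P_-(\eta+V)=0,\qquad P_-\left((e_*+t\eta)V\right)=0,\\
[V]_{-1}=1,\qquad [V]_0=[V]_1=[\eta]_0=0.
\end{gather*}

(c) Consider a vertex $ri$ with $r\in\mathcal{T}$. Keep the notation of (b), and write $\tilde\eta=Y_{r,i}$, $Z=Z_{ri,i}$, $\tilde e=e_{c(r)}$. Then $(u_{ri},v_{ri})=(\tilde e+t\tilde\eta,\,tV+t^2Z)$. The quotient $\mu=\tilde e/e_*$ is a unit of $\W_+$. We require
\[P_-(\tilde\eta+V+tZ)=0,\qquad P_-\left((\tilde\eta-\mu\eta)V+(\tilde e+t\tilde\eta)Z\right)=0.\]
The two expressions to which $P_-$ is applied are
\begin{equation}\label{eq:top}
t^{-1}(u_{ri}+v_{ri})\qquad\text{and}\qquad t^{-2}(u_{ri}v_{ri}-\mu\, u_{*i}v_{*i}).
\end{equation}

(d) Consider a vertex $rIj$ with $r\in\mathcal{T}$. Let $(u,v)$ and $(u',v')$ be the pairs of $*Ij$ and $rIj$, and let $a=a(Ij)$. By (\ref{eq:weights}), the element $g$ in (\ref{eq:g}) equals $\vartheta(I)(G_u,\ep^{-1}G_v)$, where
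\[G_u=Z_{rI,j}\,(u-v')\,\omega_u^{-a},\qquad G_v=Z_{rIj,j}\,(v-u')\,(P_-Y_{*Ij,j})^{-a}.\]
We can write $\Lambda_{u,v}=\Lambda_0+t(N_1,N_2,N_3)$, with operators $N_k$ which are holomorphic in $(\ep,S)$ and uniformly bounded. We require
\begin{align*}
P_-G_u+\ep N_1(\ep G_u,G_v)&=0,\\
P_-G_v+tN_2(\ep G_u,G_v)&=0,\\
\ep[G_u]_0-[G_v]_0+tN_3(\ep G_u,G_v)&=0.
\end{align*}
For $\ep\neq0$ these three equations are equivalent to $\Lambda_{u,v}(g)=0$.

(e) For every root $x$ we require $[Y_{x,1}]_1=0$.

\smallskip
Consider a point $(0,S)$ at which $P_-Y_{*j,j}=z^{-1}$ for all $j$. On a neighborhood of it all the equations are defined, holomorphic and uniformly bounded. Together they form a holomorphic map $\Phi(\ep,S)$ into a Banach space of bounded families which are holomorphic in the root.

\medskip
\emph{Stage 3. The system at $\ep=0$.}
We solve $\Phi(0,S)=0$ in four steps.

\begin{enumerate}
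\item Equations (b) and the first equation in (c) say exactly that
\[P_{<2}V=z^{-1},\qquad P_{<1}\eta=-z^{-1},\qquad P_-\tilde\eta=-z^{-1}.\]

\item In (d) we now have $G_u=e^{1-a}Z_{rI,j}$ and $G_v=-ez^aZ_{rIj,j}$. So (d) says exactly that
\[P_{<a-1}Z_{rI,j}=0,\qquad P_{<-a}Z_{rIj,j}=0.\]
The terms of index less than $-1$ of $(\tilde\eta-\mu\eta)V$ are known from step 1. Hence the corresponding terms of the second equation in (c) prescribe $P_{<-2}Z_{ri,i}$. Together with (a), these are precisely the data of lemma \ref{lem:cousin} for the integers (\ref{eq:k}). They determine every $S_{rI}$, and $S_{rI}=0$ when $|I|\geq2$.

\item The only part of (c) not yet used is the coefficient of $z^{-1}$ in the second equation. It is the sum of $[\tilde\eta]_0$ and of quantities already determined, so it prescribes $[\tilde\eta]_0$.

\item For each basic vertex, steps 1 and 3 together with (a) and (e) provide precisely the data of lemma \ref{lem:cousin}, with $(k_1,\dots,k_4)$ a permutation of $(2,1,1,1)$. They determine $S_x$.
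\end{enumerate}

This gives a solution $S^0$. Only finitely many operators have been inverted, up to their holomorphic dependence on a parameter in $\overline{A'}$. So $S^0$ is bounded and holomorphic in the root.

We claim that the same four steps solve the linear equation $\partial_S\Phi(0,S^0)\delta S=f$ uniquely for every $f$, with $\|\delta S\|\leq C\|f\|$. Only two terms of $\Phi(0,\cdot)$ are not affine, and we have to check that their derivatives respect the order of the steps.

The first term is $G_v$ in (d). The variation of its last factor is multiplied by $Z_{rIj,j}$, which vanishes at $S^0$. So step 2 for (d) is unchanged.

The second term is the product in (c), whose variation is
\[P_-\left((\delta\tilde\eta-\mu\,\delta\eta)V+(\tilde\eta-\mu\eta)\,\delta V\right).\]
At $S^0$ both $V$ and $\tilde\eta-\mu\eta$ lie in $z^{-1}\W_+$. So this expression involves only $P_{<1}\delta\eta$, $P_{<1}\delta V$ and $P_{<1}\delta\tilde\eta$. All of these are found in step 1, except for $[\delta\tilde\eta]_0$. The latter contributes only the term $[\delta\tilde\eta]_0z^{-1}$, and it is found in step 3. This proves the claim.

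By the implicit function theorem, $\Phi(\ep,S)=0$ has a solution $S=S^0+O(\ep)$ for all small $\ep$.

\medskip
\emph{Stage 4. Conclusion.}
Let $\ep>0$ be small. By (a) and induction on the length of the word, every $\sigma_x$ is admissible.

Equations (b) give $P_-(e_*V)=O(t)$ and $[V]_{-1}=1$, and so $P_-V=z^{-1}+O(t)$. Since $v_{xi}=v_{*i}+O(t^2)$, all the pairs satisfy (\ref{eq:shape}).

The pairs of the vertices $*i$ are glued by (b). Those of the vertices $ri$ are then glued by (c) and (\ref{eq:top}). Finally, by (d) and lemma \ref{lem:transfer}, the pair of $rIj$ is glued as soon as the pair of $*Ij$ is. We have $*Ij=r'I'$ with $r'\in\mathcal{T}$ and $|I'|=|I|$, so induction on the length shows that all the pairs are glued. \qed

\section{The lamination}\label{sec:lam}

We now discard the auxiliary root $*$, together with the roots outside $A$, and we add limit vertices. Let $T$ be the set formed by the vertices with root in $A$ and by the left infinite words $\dots i_{-2}i_{-1}i_0$. Two elements of $T$ are close if they have a long common final word, or if they differ only in their roots and the roots are close. With this topology $T$ is compact.

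Let $T_i\subset T$ be the open and closed subset of elements which end in $i$. These have type $\lambda_i$. The map $x\mapsto xi$ is a homeomorphism from $T\backslash T_i$ to $T_i$.

For an infinite word $x$ we let $\sigma_x$ be the limit of $\sigma_{*I}$, as $I$ runs through the final words of $x$. By point 2 of proposition \ref{pro:exist} the limit exists and $x\mapsto\sigma_x$ is continuous on $T$. All the conclusions of the proposition extend to $T$ by continuity.

\subsection{Disjointness}
Proposition \ref{pro:exist} only gives upper bounds for the distance between two sheets. We are going to see that these bounds force the difference to be close to a non-zero multiple of a zero-free section.

For a word $I$ ending in $i$, let $s_I\in\B$ be given by the meromorphic section of $\mathcal{O}(2)|_{Q_{\lambda_i}}$ with divisor
\[-(a(I)+1)\,p_i+\sum_{j\neq i}(a(Ij)-1)\,p_j,\]
normalized by $[\dot\varphi_i(s_I)]_{-a(I)-1}=1$. It exists because this divisor has degree four, by (\ref{eq:balance}). The sections $s_I$ are zero-free, and only finitely many of them are distinct.

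\begin{proposition}\label{pro:disjoint}
For small $t>0$, distinct elements $x,x'\in T_i$ have disjoint bodies, and the necks of $(u_x,v_x)$ and $(u_{x'},v_{x'})$ are disjoint.
\end{proposition}
\begin{proof}
Removing the longest common final word from $x$ and $x'$ leaves two elements $y,y'\in T$ of different types. We fix them and put $d=|c(y)-c(y')|>0$. For every word $I$ which can follow both $y$ and $y'$, let
\[\Delta_I=t^{-h(I)}(\sigma_{y'I}-\sigma_{yI}),\qquad n_I=\|\Delta_I\|.\]
We denote by $I^-$ the word $I$ without its last letter, and we set $n_{I^-}=d$ if $|I|=1$. Point 2 of proposition \ref{pro:exist} gives
\begin{equation}\label{eq:apriori}
n_I\leq C\ep^{-|I|}.
\end{equation}

\emph{Stage 1. Passage through a neck.}
We apply lemma \ref{lem:transfer} to the pairs of $yIj$ and $y'Ij$, with $a=a(Ij)$. They have the same function $e=zm$. By (\ref{eq:shape}) and the mean value theorem,
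\[t^{-h(I)}g=\left(e^{1-a}\dot\varphi_j(\Delta_I),\;-ez^a\dot\varphi_j(\Delta_{Ij})\right)+O(t)(n_I+n_{Ij}).\]
Both pairs are glued, so $\Lambda_0(g)=O(t)\|g\|$. The three components of this estimate give
\begin{align}
P_{<a-1}\dot\varphi_j(\Delta_I)&=O(t)(n_I+n_{Ij}),\label{eq:out}\\
P_{<-a}\dot\varphi_j(\Delta_{Ij})&=\gamma_{Ij}\,z^{-a-1}+O(t)(n_I+n_{Ij}),\label{eq:in}
\end{align}
where
\begin{equation}\label{eq:gamma}
\gamma_{Ij}:=-m(0)^{-a}\,[\dot\varphi_j(\Delta_I)]_{a-1}.
\end{equation}

For a single letter $j$, the pairs of $yj$ and $y'j$ have different functions $e=zm$ and $e'=zm'$. In this case
\begin{equation}\label{eq:first}
u_{y'j}-u_{yj}=e'-e+O(td).
\end{equation}
If $y$ and $y'$ are both roots, this follows from Cauchy's estimate on $A'$. Otherwise $d$ is bounded below and it is immediate. Lemma \ref{lem:transfer} with $a=2$ now involves
\[g=\left((m'-m)/m,\;-e'z^2\dot\varphi_j(\Delta_j)\right)+O(t)(d+n_j).\]
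So (\ref{eq:in}) also holds for empty $I$, with $d$ in place of $n_I$ and with
\[\gamma_j:=\frac{1}{m'(0)}-\frac{1}{m(0)}.\]
By (\ref{eq:diff}) we have $C^{-1}d\leq|\gamma_j|\leq Cd$.

\smallskip
\emph{Stage 2. Passage through a body.}
Admissibility gives $P_-\dot\psi_j(\Delta_I)=O(t)n_I$ for all $j$. This estimate, together with (\ref{eq:out}) and (\ref{eq:in}), bounds the image of $\Delta_I-\gamma_Is_I$ under the isomorphism of lemma \ref{lem:cousin} for the integers (\ref{eq:k}). Hence
\begin{equation}\label{eq:body}
\|\Delta_I-\gamma_Is_I\|\leq Ct\left(n_{I^-}+n_I+\max_jn_{Ij}\right).
\end{equation}
Since $|\gamma_I|\leq Cn_{I^-}$, there is a constant $C_1$ such that for small $t$
\begin{equation}\label{eq:rec}
n_I\leq C_1n_{I^-}+C_1t\max_jn_{Ij}.
\end{equation}

Fix $I$, and let $M$ be the supremum of $\ep^{|J|}n_{IJ}$ over all $J$, the empty one included. It is finite by (\ref{eq:apriori}). Applying (\ref{eq:rec}) to every $IJ$ we get $M\leq C_1n_{I^-}+2C_1\ep M$. So for small $\ep$
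\[n_I\leq M\leq 2C_1n_{I^-}.\]
This holds for all $I$. Therefore (\ref{eq:body}) becomes
\begin{equation}\label{eq:cone}
\|\Delta_I-\gamma_Is_I\|\leq C_2\,t\,n_{I^-}.
\end{equation}

\smallskip
\emph{Stage 3. The leading term dominates.}
Let $\delta>0$ be a small constant, for which lemma \ref{lem:bodies} holds for all the $s_I$. We prove by induction on $|I|$ that, for small $t$,
\begin{equation}\label{eq:dom}
\gamma_I\neq0,\qquad\|\Delta_I-\gamma_Is_I\|\leq\delta|\gamma_I|.
\end{equation}
For $|I|=1$ this follows from (\ref{eq:cone}) and $|\gamma_I|\geq C^{-1}d$.

Assume it for $I$. The section $s_I$ vanishes at $p_j$ to order exactly $a(Ij)-1$. If $\delta$ has been chosen small enough, (\ref{eq:gamma}) therefore gives $|\gamma_{Ij}|\geq C_3^{-1}|\gamma_I|$, and we also have $n_I\leq C_3|\gamma_I|$. Here $\delta$ and $C_3$ depend only on the data of section \ref{sec:def}. By (\ref{eq:cone}),
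\[\|\Delta_{Ij}-\gamma_{Ij}s_{Ij}\|\leq C_2C_3^2\,t\,|\gamma_{Ij}|.\]
So (\ref{eq:dom}) holds for $Ij$ provided that $C_2C_3^2t\leq\delta$, a condition which is independent of $y$, $y'$ and $I$.

\smallskip
To finish, write $x=yI$ and $x'=y'I$. By (\ref{eq:dom}) and lemma \ref{lem:bodies} the two bodies are disjoint, and $v_{x'}-v_x$ has no zeros and has winding number $-a(I)-1$. Likewise $u_{x'}-u_x$ has no zeros and has winding number $a(I)-1$. For $|I|\geq2$ this is lemma \ref{lem:bodies} applied to $I^-$, and for $|I|=1$ it follows from (\ref{eq:first}) and (\ref{eq:diff}). By lemma \ref{lem:neck} the necks are disjoint.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of theorem \ref{thm:pencil}]
Let $X_t$ be the union of the bodies of all $x\in T$ and of the necks of all $x\in T_1\cup\dots\cup T_4$. These are continuous families of compact curves with compact parameter spaces, so $X_t$ is compact.

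We first check that the pieces meet only along the boundary circles at which they are glued.
\begin{itemize}
\item Two necks over the same disk, or two bodies of the same type, are disjoint by proposition \ref{pro:disjoint}.
\item A neck and a cap are disjoint by point 1 of lemma \ref{lem:neck}, because $\ell_\lambda-\ell'_\mu$ is bounded away from zero.
\item Let $\lambda\neq\lambda'$ be roots. Then $Q_{\lambda'}+\sigma_{\lambda'}=Q_\lambda+\sigma'$, where $\sigma'-\sigma_\lambda=(\lambda'-\lambda)(R+O(t))$ by Cauchy's estimate. Since $R$ is zero-free, lemma \ref{lem:bodies} shows that the two bodies are disjoint when $|\lambda-\lambda'|$ is less than a constant independent of $t$.
\item Any other two bodies have types whose distance is bounded below. They are $O(t)$-close to disjoint compact parts of the corresponding conics, and hence they are disjoint for small $t$.
\end{itemize}

Each boundary circle of a body is a boundary circle of exactly one neck. Near it their union is a continuous graph over $z$ which is holomorphic off the circle, and hence holomorphic. So the pieces fit together into smooth holomorphic curves without boundary. These are the leaves.

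Let $q\in X_t$ lie on the piece, or on the boundary circle, with parameter $x$. By compactness and disjointness, the pieces whose parameters lie outside a given neighborhood of $x$ stay away from $q$. Near $q$ the remaining ones are the zero sets of holomorphic functions which depend continuously on the parameter. The function with parameter $x$ has non-zero differential at $q$. By the implicit function theorem these curves form a continuous family of disjoint graphs, as required in definition \ref{def:lam}. Thus $X_t$ is a compact lamination.

The leaf through the body of $x$ contains the bodies of all the elements $xI$, and there are infinitely many of them. So it meets a fiber of $\pi$ over $\Omega$ in infinitely many points, and it is not compact.

Let $L_\lambda$ be the leaf through the body of the root $\lambda$, and let $K$ be the union of the pieces indexed by infinite words. The leaf $L_\lambda$ consists of spheres with four holes, joined according to the regular tree of valence four. Hence it is a sphere minus a Cantor set. For every $x\in T$, the limits of the elements $xI$ as $|I|\rightarrow\infty$ are exactly the infinite words. This proves point 1.

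The equations of $L_\lambda$ are holomorphic in $\lambda$. So the disjoint union of the $L_\lambda$, $\lambda\in\mathrm{int}A$, is a complex surface on which $\lambda$ is a submersion. Its natural map to $\CP^2$ is holomorphic and injective, and hence it is an open embedding. This proves point 2.

A transverse invariant measure induces a finite measure $\nu$ on the space $T$ of bodies, and it is determined by $\nu$. Invariance along the necks over $D_i$ gives $\nu(T_i)=\nu(T\backslash T_i)$, that is, $\nu(T_i)=\nu(T)/2$. The four sets $T_i$ are disjoint, so $\nu=0$. This proves point 3.

As $t\rightarrow0$ the equations of the bodies converge uniformly to those of the conics, and the equations of the necks converge uniformly to $W(W-e)$. The limit curves are smooth away from the base points. This gives point 4.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Apply theorem \ref{thm:pencil} with $A$ a closed disk. The open set $U$ is connected, because it submerses onto a disk with connected fibers. Its closure is $X_t$, by point 1 and the continuous dependence of $L_\lambda$ on $\lambda$.

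The set $E$ is a bounded subset of an affine chart, and $U$ contains a ball of that chart. A dilation centered at the center of this ball takes $U$ to an open set containing $E$. The image of $X_t$ under the dilation is the required lamination.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:surf}]
Let $f$ be a finite morphism from the surface onto $\CP^2$, and let $B$ be its branch curve. Choose a pencil of conics whose four base points are not on $B$. All but finitely many members avoid the singular points of $B$ and are transverse to $B$. Choose the $\lambda_i$ and the disk $A$ among the parameters of these members. By point 4 of theorem \ref{thm:pencil}, for small $t$ the lamination $X_t$ meets $B$ only at smooth points, and transversely.

Over such a point $f$ has the local form $(x,y)\mapsto(x^k,y)$, with $B=\{x=0\}$. The disjoint graphs $y=f_\tau(x)$ lift to the disjoint graphs $y=f_\tau(x^k)$. So $f^{-1}(X_t)$ is a compact lamination with non-empty interior. A compact leaf of it would project onto a compact leaf of $X_t$.
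\end{proof}

\begin{proof}[Proof of corollary \ref{cor:levi}]
Let $A$ be a closed disk, and let $H\subset U$ be the preimage under $\lambda$ of a circle in its interior. By point 2 of theorem \ref{thm:pencil}, $H$ is an embedded real analytic Levi-flat hypersurface. The pieces indexed by words of length at most $n$ form an exhaustion of $H$ by proper compact subsets.

A path in $H$ which leaves every compact set must cross infinitely many bodies from one boundary circle to another. Its projection by $\pi$ then travels infinitely many times between distinct disks $D_i$, so it has infinite length. The differential of $\pi$ is bounded on the compact set $X_t$. Hence the path itself has infinite length.
\end{proof}

\subsection{Further directions}
The foliation of $U$ is holomorphic, but our construction does not produce a holomorphic foliation of $\CP^2$ tangent to it. So theorem \ref{thm:main} does not decide the problem of \cite{CLS88}.

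A minimal compact lamination in $\CP^2$ has empty interior. Indeed, its interior is saturated, by invariance of domain, and it cannot be all of $\CP^2$. We do not know whether a minimal compact lamination can have positive volume.

\end{document}
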